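# GAUSSIAN PROCESSES, CHARACTERISTIC CLASSES AND UNBOUNDED EXCURSION SETS

Claude

*Autonomous unpublished manuscript*

We study the excursion sets $y^{-1}(D)$ of smooth, isotropic, vector valued Gaussian fields. The Gaussian kinematic formula gives their mean local geometry, but does not say whether they reach infinity. We show that one topological invariant of $D$ forces an unbounded component, in every codimension, as soon as the excursion set is at least two dimensional. The covariance need only decay like some power. Examples include the common zero set of $k$ independent fields in dimension $k+2$, and the degeneracy loci of Gaussian matrix fields.

The proof twists the field by a vector bundle to produce long curves, uses one spare dimension to steer them around singularities, and reaches infinity through a noise sensitivity estimate.

*Key words and phrases.* Gaussian fields, excursion sets, percolation, characteristic classes, random waves, noise sensitivity.

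**1. Introduction.** The purpose of this paper is to find out when the excursion set of a Gaussian related field has an unbounded component.

Let $y=(y_1,\dots,y_k)$ be a smooth random field on $\mathbb R^d$ with independent, identically distributed, isotropic Gaussian components, and let $D\subset\mathbb R^k$. The average local geometry of the *excursion set* $y^{-1}(D)$ is well understood. For suitable compact $M$, the Gaussian kinematic formula of Taylor and Adler [1, 19] gives the mean Lipschitz–Killing curvatures as

$$\mathbb E\{\mathcal L_i(M\cap y^{-1}(D))\}=\sum_{j=0}^{\dim M-i}\begin{bmatrix}i+j\\ j\end{bmatrix}(2\pi)^{-j/2}\mathcal L_{i+j}(M)\,\mathcal M^\gamma_j(D).\tag{1.1}$$

The covariance enters only through the $\mathcal L_{i+j}(M)$, and $D$ only through the functionals $\mathcal M_j^\gamma(D)$.

Formulae of this kind are often read as statements about connectivity. For $k=1$ and $d=3$, the mean Euler characteristic of $\{y\ge u\}$ per unit volume is a positive multiple of $(u^2-1)e^{-u^2/2}$, and cosmologists take its negativity near $u=0$ to signal a sponge filling space [8]. However, a cloud of small pretzels also has negative Euler characteristic. The $\mathcal L_i$ are integrals of local quantities, and cannot tell the two apart.

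We shall give a criterion for unboundedness which, like (1.1), separates $D$ from the covariance. Suppose that $D$ has codimension $c$. Its orthogonal symmetries determine a mod 2 characteristic class of degree $c$, and we call $D$ *essential* if this class is not zero. An elementary definition is in Section 2. Our main result is that

$$D\text{ essential and }d\ge c+2\quad\Longrightarrow\quad y^{-1}(D)\text{ almost surely has an unbounded component.}\tag{1.2}$$

The same holds for all small translates of $D$ simultaneously [cf. Theorem 3.1].

1.1. *What was known?* Earlier work concerns real valued fields, and goes back to Molchanov and Stepanov [10]. In the plane, level lines are bounded when the correlations are positive [2], and nonzero level lines are bounded much more generally [12]. Sarnak [16] conjectured that, for $d\ge3$, the zero set of the monochromatic random wave has an unbounded component. Duminil-Copin, Rivera, Rodriguez and Vanneuville [7] proved the corresponding statement for a class of positively correlated fields with rapid decay, and Rivera [14] deduced it for monochromatic waves in high dimension. For the discrete free field, see [5].

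The case $k=1$, $D=\{0\}$ of (1.2) contains Sarnak's conjecture. Our concern, however, is with general $D$, and above all with $c\ge2$, for which we know of no published result of this type. There the scalar methods have nothing to start from. A set of codimension two does not separate space, so there are no two phases to exchange and no planar duality. Nor is there an order on $\mathbb R^k$ for which the FKG inequality would help.

1.2. *Some implications.* A point is essential. Thus the common zero set of $k$ independent fields has an unbounded component whenever $d\ge k+2$. For example, the vortex surfaces of a complex random wave in $\mathbb R^4$ are not all closed. Since nearby fibres behave in the same way, the conjunction set $\{\min_i y_i\ge u\}$ is also unboundedly connected for some $u>0$.

Singular sets are allowed as well. If $y$ is a $p\times q$ matrix of independent fields, $p\le q$, then the set on which it drops rank has an unbounded component whenever $d\ge q-p+3$. Here the number of fields, $pq$, may be far larger than $d$.

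1.3. *Topology.* The characteristic class enters as follows. Take several independent copies of $y$ and mix them with slowly varying coefficients, so as to obtain a random section of a nontrivial vector bundle. Locally, the section looks like $y$. Globally, it cannot avoid $D$. With $c+1$ dimensions available, it must meet $D$ along a long curve. With $c+2$, the curve can also be kept away from the rare places where $y$ is nearly tangent to $D$. A curve of this kind survives small perturbations of the field, and that is the room needed for a sharp threshold argument.

The use of twisted boundary conditions to exclude short range behaviour is familiar in physics, and Sheffield and Yadin [18] used topology to force long curves in a lattice model of vortices. The gain from a spare dimension is in the spirit of Lusternik–Schnirelmann theory. The probabilistic part builds on Schramm and Steif [17], on the explorations of Duminil-Copin, Raoufi and Tassion [6], and on the isoperimetric arguments and splitting of scales of Dewan and Muirhead [4, 11].

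1.4. *More on the assumptions.* Neither hypothesis in (1.2) can be dropped. By [2], the conclusion can fail for $c=1$, $d=2$. The set $D=\{-u,u\}\subset\mathbb R$ is symmetric but not essential, and for large $u$ its excursion set in $\mathbb R^3$ has only bounded components (this follows from Lemma 4.1). On the other hand, we need neither positive correlations nor a spectral density.

1.5. *The route.* Sections 2 and 3 define essential sets and state the theorem. Section 4 introduces a discrete model whose infinite paths can be moved onto $y^{-1}(D)$. Section 5 uses topology to bound its connection probabilities below by a power. Sections 6 and 7 show that this bound is incompatible with the absence of infinite paths.

**2. Essential sets.** Let $1\le c\le k$. We call $D\subset\mathbb R^k$ *admissible of codimension $c$* if it is closed and semialgebraic, and has a closed semialgebraic subset $D_0$ such that:

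- $D_0$ is empty or has codimension at least $c+3$ in $\mathbb R^k$;
- $D\setminus D_0$ is a smooth submanifold of codimension $c$.

Let $G$ be a closed subgroup of $O(k)$ preserving $D$ and $D_0$. Let $X$ be a closed, connected, smooth manifold of dimension $c$, and $P\to X$ a smooth principal $G$-bundle. Every fibre of the Euclidean vector bundle $E=P\times_G\mathbb R^k$ then contains a copy of the pair $(D,D_0)$.

A smooth section of $E$ is *generic* if it misses $D_0$ and is transverse to $D\setminus D_0$. Such a section meets $D$ finitely often. The parity of this number does not depend on the section, since a generic homotopy also misses $D_0$, and meets $D$ in a compact one dimensional manifold.

DEFINITION 2.1. An admissible $D$ is *essential* if, for some $G$, $X$ and $P$, generic sections meet $D$ an odd number of times.

By Thom's theorem on the representability of mod 2 homology classes [20], this says that the equivariant class of $D$ in $H^c(BG;\mathbb Z_2)$ is nonzero. We shall only use the definition.

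In the following examples, $G$ has two elements, $X=\mathbb{RP}^c$ and $P=S^c$, with coordinates $(s_0,\dots,s_c)$. Sections are equivariant maps $S^c\to\mathbb R^k$.

(i) *The origin.* Here $c=k$ and $G=\{\pm I\}$. The section $(s_1,\dots,s_k)$ has exactly one zero in $\mathbb{RP}^k$, and it is transverse.

(ii) *Matrices of deficient rank.* Let $D$ be the set of $p\times q$ matrices of rank less than $p$, where $p\le q$, and let $D_0$ be those of rank less than $p-1$. Then $c=q-p+1$, and $D_0$ is empty or has codimension $2c+2\ge c+3$. Let $G$ change the sign of the first row. The section with first row $(s_1,\dots,s_c,0,\dots,0)$ and remaining rows $e_{c+1},\dots,e_q$ meets $D$ once, transversally.

(iii) *Odd maps.* Let $D=F^{-1}(0)$ for an odd polynomial map $F:\mathbb R^k\to\mathbb R^c$, and suppose that the critical points of $F$ in $D$ form a set $D_0$ of codimension at least $c+3$. Composing a generic section with $F$ and applying (i) shows that $D$ is essential.

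**3. The main result.** We assume that $y_1,\dots,y_k$ are independent copies of a centered, unit variance, stationary and isotropic Gaussian field on $\mathbb R^d$, whose covariance $\kappa$ satisfies

$$\kappa\in C^\infty,\qquad |\kappa(x)|\le C|x|^{-a}\quad\text{for some }a>0.\tag{3.1}$$

This includes the Bargmann–Fock field, the band-limited fields and the monochromatic wave.

THEOREM 3.1. *Let $D\subset\mathbb R^k$ be essential of codimension $c$, let $d\ge c+2$, and let $y$ be as above. Then there is an $\varepsilon>0$ such that, with probability one, for every $w\in\mathbb R^k$ with $|w|\le\varepsilon$, the set $y^{-1}(D+w)$ contains an unbounded path.*

The statements of Section 1.2 follow from examples (i) and (ii).

The rest of the paper is the proof. Restricting $y$ to a subspace, we work from now on in dimension
$$N=c+2.$$
We write $C$ for large constants which may change from line to line. Distances between lattice points are taken in the supremum norm.

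We need three standard facts. First, decreasing $a$ if necessary, we may assume that $a\le1$ and that the spectral measure $\mu$ on $\mathbb R^N$ satisfies

$$|\partial^\alpha\kappa(x)|\le C|x|^{-a}\quad(|\alpha|\le4),\qquad \mu\{|\cdot|\le s\}\le Cs^a.\tag{3.2}$$

The first bound follows by interpolation, since all derivatives of $\kappa$ are bounded. The second follows by integrating $\kappa$ against a Gaussian density of width $1/s$. All moments of $\mu$ are finite.

Second, $(y(x),\nabla y(x))$ is a nondegenerate Gaussian vector, by isotropy.

Third, suppose that the derivatives of a centered Gaussian field, up to a sufficiently high fixed order, have standard deviation at most $\sigma$ near a unit cube. By the Sobolev and Borell–TIS inequalities [1], its $C^3$ norm on the cube exceeds $u\sigma$ with probability at most $Ce^{-u^2/C}$. We call this the *tail bound*.

**4. Defects, and the beginnings of a proof.** For $h:\mathbb R^N\to\mathbb R^k$, write $jh=(h,\nabla h)$, with values in $\mathcal J=\mathbb R^k\times\mathbb R^{k\times N}$, and put $\|h\|_U=\sup_U\max(|jh|,|\nabla^2h|)$. Let $\rho(v)=\operatorname{dist}(v,D)$. The jets that we must avoid are

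$$\Sigma=\{(v,A): v\in D_0\}\cup\{(v,A): v\in D\setminus D_0,\ \operatorname{Im}A+T_vD\ne\mathbb R^k\}.$$

This set is closed, semialgebraic and $G$-invariant. Since the $c\times N$ matrices of rank less than $c$ have codimension $3$, the codimension of $\Sigma$ is at least $c+3=N+1$. Wongkew's bound [22] for tubes around algebraic sets, applied to the Zariski closure of $\Sigma$, gives

$$\operatorname{vol}\{J\in\mathcal J:|J|\le M,\ \operatorname{dist}(J,\Sigma)\le e\}\le CM^{\dim\mathcal J}e^{N+1},\qquad e\le1\le M.\tag{4.1}$$

We identify $b\in\mathbb Z^N$ with the *block* $Q_b=b+[0,1]^N$, and put $Q_b^+=b+[-1,2]^N$. Blocks at distance one are *neighbours*, and paths and clusters of blocks refer to this relation. For small $\delta>0$, let $M=\delta^{-1/(2N+2\dim\mathcal J)}$ and

$$Z_b=\min\Big\{\inf_{Q_b^+}\operatorname{dist}(jy,\Sigma),\ M-\|y\|_{Q_b^+}\Big\}.$$

This is a $1$-Lipschitz function of $y$ for the norm $\|\cdot\|_{Q_b^+}$. It is small when $y$ is either very large or nearly singular close to the block.

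4.1. *Defects form small clusters.* The proof of the next lemma is a sprinkled renormalization, of the type used in [15].

LEMMA 4.1. *If $\delta$ is small enough, the probability that a path of blocks with $Z_b\le5\delta$ leads from $0$ to distance $n$ is at most $Cn^{-100N}$.*

PROOF. Write $\pi(n,u)$ for this probability with threshold $u$. Fix an integer $L\ge2$ with $aL\ge3N+5$, and put $B=100NL$. Let

$$n_0=\lceil1/\delta\rceil,\quad n_{j+1}=n_j^L,\qquad u_0=6\delta,\quad u_{j+1}=u_j-n_j^{-5/4}.$$

For small $\delta$, all $u_j$ exceed $5\delta$. It suffices to prove that $\pi(n_j,u_j)\le n_j^{-B}$ for all $j$, since this gives $\pi(n,5\delta)\le n^{-B/L}$ for $n_j\le n\le n_{j+1}$. The constants in this proof do not depend on $\delta$.

We start with $j=0$, and put $m=2B+1$. By (3.2), there is a $d_m$ such that the jets at any $m$ points with mutual distances at least $d_m$ have a joint density bounded by $C$. For small $\delta$, a path to distance $n_0$ contains $m$ blocks, in a box of fixed size, whose sets $Q_b^+$ are this far apart.

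By the tail bound, we may assume that $\|y\|\le M/2$ on this box, at a cost smaller than any power of $\delta$. Then $Z_b\le6\delta$ implies that, at some point of a fixed $(\delta/M)$-net of $Q_b^+$, the jet lies within $C\delta$ of $\Sigma$. The net has at most $C(M/\delta)^N$ points, so (4.1) gives

$$\pi(n_0,u_0)\le C\big(M^{N+\dim\mathcal J}\delta\big)^m=C\delta^{m/2}\le n_0^{-B}.$$

For the induction step, put $n=n_j$ and $m=B+1$. A path to distance $n^L$ contains $m$ blocks with mutual distances at least $n^L/C$, each of which is joined to distance $n$. There are at most $(Cn^{LN})^m$ choices for them. Fix one, and let $\Lambda_1,\dots,\Lambda_m$ be the boxes of radius $n+2$ around these blocks.

Let $V$ list the derivatives of $y$ of order at most two at the points of $n^{-2}\mathbb Z^N$ in these boxes. It has at most $Cn^{3N}$ entries. Let $\hat V$ be the same list for independent copies $\hat y_1,\dots,\hat y_m$ of $y$, one on each box. By (3.2), the difference $K=\operatorname{Cov}V-\operatorname{Cov}\hat V$ has operator norm at most $Cn^{3N-aL}\le n^{-4}$. Hence

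$$V+\zeta\overset{d}{=}\hat V+\hat\zeta,$$

where $\zeta$ and $\hat\zeta$ are independent Gaussian vectors with covariances $n^{-4}I$ and $n^{-4}I+K$.

Couple the two sides so that they are equal. Outside an event of probability $e^{-\sqrt n}$, the entries of $\zeta$ and $\hat\zeta$ are at most $n^{-3/2}$, and all the fields have $C^3$ norm at most $n^{1/2}$ on the boxes. In that case $\|y-\hat y_i\|_{\Lambda_i}\le Cn^{-3/2}\le n^{-5/4}$ for each $i$. Therefore

$$\pi(n_{j+1},u_{j+1})\le(Cn^{LN})^m\big(\pi(n,u_j)^m+e^{-\sqrt n}\big)\le Cn^{-Lm}\le n_{j+1}^{-B}.\qquad\square$$

We now fix $\delta$ and $M$ for good.

4.2. *Moving a path onto the excursion set.* Away from defects, it is enough to stay close to $D$.

LEMMA 4.2. *There is an $\varepsilon>0$ with the following property. Suppose that a path lies in blocks with $Z_b\ge\delta$, and that $\rho(y)\le\varepsilon$ along it. Then, for every $|w|\le\varepsilon$, there is a path in $y^{-1}(D+w)$ at pointwise distance less than one from it.*

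PROOF. For such a block, the jets of $y$ on $Q_b^+$ lie in the compact set $\mathcal J_0=\{J:|J|\le M,\ \operatorname{dist}(J,\Sigma)\ge\delta\}$. We claim that there are $\varepsilon_1,\sigma>0$ such that, if $(v,A)\in\mathcal J_0$, $|v'-v|\le\varepsilon_1$ and $\rho(v')\le\varepsilon_1$, then $\rho^2$ is smooth near $v'$ and

$$|A^*\nabla(\rho^2/2)(v')|\ge\sigma\rho(v').$$

Indeed, $v$ is at distance at least $\delta$ from $D_0$. For small $\varepsilon_1$, the point $v'$ therefore lies in a tubular neighbourhood of $D\setminus D_0$, where $\nabla(\rho^2/2)$ is a normal vector of length $\rho$. If no $\varepsilon_1$ and $\sigma$ worked, compactness would give $(v,A)\in\mathcal J_0$, with $v\in D\setminus D_0$, and a unit normal at $v$ annihilated by $A^*$. This jet would lie in $\Sigma$, which is impossible.

Take $2\varepsilon<\min(\varepsilon_1,\sigma)$, and let $U(x)=\rho(y(x)-w)$. Move every point of the path by the downward gradient flow of $U^2/2$. By the claim,

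$$\dot U\le-\sigma|\dot x|\qquad\text{and}\qquad\dot U\le-\sigma^2U.$$

Each trajectory thus has length at most $2\varepsilon/\sigma<1$, and stays in the set $Q_b^+$ where the claim applies. It converges to a zero of $U$ at a uniform exponential rate, so its limit depends continuously on its starting point. $\square$

4.3. *A discrete model.* Put $\eta=\min(\varepsilon/2,\delta)$. Divide each block into equal closed cubes, called *cells*, of diameter at most $\eta/(2M)$. For $t\in[0,\eta]$, we make the following definitions.

- A block $b$ is *defective* if $Z_b-4\delta\le t$.
- A cell $q$ of the block $b$ is *open* if $2\delta-Z_b\le t$ and $\sup_q\rho(y)-\eta\le t$.
- The *floor* is $\mathbb F=\mathbb Z^{N-1}\times\{0\}$, and $\mathcal K_t$ is the union of the defective clusters that meet it.
- A block is *accessible* if it lies within distance one of $\mathbb F\cup\mathcal K_t$.

We call the left-hand sides of these three inequalities *scores*. Each block has a fixed, finite number of them, and each is $1$-Lipschitz in $y$. The accessible region is a thin layer around the floor, enlarged just enough to allow detours around defects. We confine ourselves to it because a monochromatic wave is too rigid to be explored economically in all of space.

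Write $b=(b',b_N)$, and call the set of blocks with a given $b'$ a *column*. Let $E_n(t)$ be the event that a path of touching open cells, all in accessible blocks, leads from the column $b'=0$ to a column with $|b'|\ge n$. Put

$$\theta_n(t)=\mathbb P\{E_n(t)\}.$$

The event increases with $t$ and decreases with $n$, and the model is invariant under horizontal lattice translations. Lemma 4.1 applies to the defective clusters for all $t\le\eta$. By the Borel–Cantelli lemma, every column contains only finitely many accessible blocks.

Our goal is to prove that

$$\inf_n\theta_n(\eta)>0.\tag{4.2}$$

This implies Theorem 3.1. Indeed, by (4.2) and König's lemma, there is with positive probability an infinite self-avoiding path of cells that are open for $t=\eta$. The existence of such a path, accessible or not, is invariant under $\mathbb Z^N$. Since $\kappa$ tends to zero, $y$ is mixing, and so the probability is one. Along the path, $Z_b\ge\delta$ and $\rho(y)\le\varepsilon$, and Lemma 4.2 applies.

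**5. A topological interlude.** This is the only section in which we use that $D$ is essential.

PROPOSITION 5.1. *For all large $n$, we have $\theta_n(0)\ge n^{-5N}$.*

PROOF. *The twisted field.* Let $X$, $P$ and $E$ be as in Definition 2.1. Give $X$ a Riemannian metric, and embed $E$ isometrically in a trivial bundle $X\times\mathbb R^{k'}$. Let $Y$ be a field with $k'$ independent components, each distributed as $y_1$.

A frame $F\in P$ over $\xi\in X$ is an isometry from $\mathbb R^k$ onto the fibre $E_\xi\subset\mathbb R^{k'}$. Thus $F^*Y$ has the law of $y$. Changing the frame multiplies this field by an element of $G$. Its scores, and its distance to $D$, therefore depend only on $\xi$. We write $Z_b^\xi$ and $\rho^\xi(x)$ for the resulting quantities. They are Lipschitz in $\xi$, with constant at most $C$ times the local norm of $Y$.

Put $R=n^4$, and let $\Xi$ be a $(1/n)$-net of $X$ with at most $Cn^c$ points. By the tail bound and Lemma 4.1, the following hold with probability tending to one:

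(a) $\|Y\|\le\log n$ on $[-3,R+3]^N$;

(b) for every $\xi_0\in\Xi$, each cluster of $\{b:Z_b^{\xi_0}\le5\delta\}$ meeting $[0,R]^N$ has diameter at most $n$.

Assume both. By (a), moving $\xi$ a distance at most $2/n$ changes $Z_b^\xi$ and $\rho^\xi$ by less than $\eta/4$, for large $n$.

Triangulate $X$, send its vertices to points in general position in $[0,1]^c$, and extend affinely. The resulting map $\varphi$ is bi-Lipschitz on each simplex. Define

$$\Omega=X\times[0,1]\times[\tfrac12,R],\qquad\Phi(\xi,u,z)=(R\varphi(\xi),Ru,z)\in[0,R]^N.$$

Give $\Omega$ the product metric in which the first two factors are scaled by $R$. Then $\Phi$ is Lipschitz, uniformly in $n$. Fix $e\in(0,1]$ such that points within distance $e$ have images within distance $1/4$. A *chain* is a finite sequence in $\Omega$ with steps of length at most $e$.

The preimage of a set of diameter $r\ge1$ is covered by $C$ sets of diameter $Cr$. Consequently,

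$$\text{a chain or arc whose image has diameter at most }r\text{ has diameter at most }C_1r.\tag{5.1}$$

*A hypersurface avoiding the defects.* Call $\omega=(\xi,u,z)$ *bad* if $\Phi(\omega)$ lies in a block with $Z_b^\xi\le3\delta$, and call such a block a *witness*. Consecutive points of a chain of bad points have equal or neighbouring witnesses.

Every bad chain has diameter at most $C_2n$, where $C_2=3C_1\sqrt N$. Otherwise, some initial part of it has diameter between $C_2n$ and $C_2n+1$. On this part, $\xi$ stays within $2/n$ of a single $\xi_0\in\Xi$, so all the witnesses belong to one cluster of $\{Z^{\xi_0}_b\le4\delta\}$. This contradicts (b) and (5.1).

Let $S$ consist of the bottom $\{z=\frac12\}$ of $\Omega$, together with all bad chains that start within distance $e$ of it. Then $z\le Cn$ on $S$, and any bad point at distance less than $e$ from $S$ belongs to $S$. Choose a smooth function $\beta$ on $\Omega$ with

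$$|\beta-(\operatorname{dist}(\cdot,S)-e/2)|<e/4.$$

It is negative on the bottom and positive on the top. Its zero set lies within distance $e$ of $S$ and contains no bad point.

*A long curve.* Projecting $Y(\Phi(\omega))$ orthogonally onto $E_\xi$ defines a continuous section of the pullback of $E$ to $\Omega$. Approximate it within $\eta/4$ by a smooth section which misses $D_0$ and is transverse to $D\setminus D_0$, both on $\Omega$ and on all its faces. This is possible by Sard's theorem, since $\dim\Omega=c+2$.

The new section meets $D$ on a compact surface $H\subset\Omega$. Adding a small constant to $\beta$, we may assume that $0$ is a regular value of $\beta$ on $H$ and on its boundary. Then $\Gamma=H\cap\{\beta=0\}$ is a compact one dimensional manifold, whose endpoints lie in $\{u=0\}\cup\{u=1\}$.

The set $H\cap\{u=0\}\cap\{\beta\le0\}$ is also a compact one dimensional manifold, and so has an even number of endpoints. These are of two kinds. Those on the bottom are the points at which a generic section over $X$ meets $D$, and their number is odd because $D$ is essential. The others are the endpoints of $\Gamma$ in $\{u=0\}$, whose number must therefore be odd as well. Hence some arc of $\Gamma$ runs from $\{u=0\}$ to $\{u=1\}$.

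*Untwisting.* Take a subarc $\Gamma'$ of diameter $n^2$. There is a $\xi_0\in\Xi$ such that $\xi$ is within $2/n$ of $\xi_0$ throughout the $2C_2n$-neighbourhood of $\Gamma'$. Consider the model of Section 4.3 for the field $F^*Y$, with $F$ a frame over $\xi_0$, and for $t=0$.

Let $\omega\in\Gamma'$ and $x=\Phi(\omega)$. Since $\omega$ is not bad, every block containing $x$ has $Z_b^{\xi_0}\ge2\delta$. Also $\rho^{\xi_0}(x)\le\eta/2$, and the gradient of the field on such a block is at most $M$. Thus every cell containing $x$ is open.

Furthermore, $\omega$ is within distance $e$ of a point $\omega'\in S$. If $\omega'$ is on the bottom, its image lies in a block of $\mathbb F$. Otherwise it ends a bad chain, whose witnesses are defective for $\xi_0$ and whose first witness lies in $\mathbb F$. In both cases, $x$ is within $1/4$ of a block of $\mathbb F\cup\mathcal K_0$. So every block containing $x$ is accessible.

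By (5.1), the path $\Phi(\Gamma')$ has diameter at least $n^2/C$, whereas its height is at most $Cn$. A horizontal translate of $E_n(0)$ therefore occurs. A union bound over $\xi_0$ and the starting column gives

$$1-o(1)\le Cn^cR^{N-1}\theta_n(0)=Cn^{5N-6}\theta_n(0).\qquad\square$$

**6. Two Gaussian inequalities.** The first is a variant of the revealment theorem of Schramm and Steif [17]. The new feature is that the observer is told in advance where the noise is abnormally large. We need this because our fields have no finite range of dependence.

Let $W=(W_i)$ be a countable family of independent white noises. Suppose that each $W_i$ is classified, according to its own value, as *tame* or not, and that it fails to be tame with probability at most $p_0$.

An *exploration* may use extra randomness independent of $W$. It is told which of the $W_i$ are tame, and sees all the others. It then looks at finitely many tame $W_i$, one at a time, each choice depending only on what it has seen so far. Let $\mathcal F$ be the $\sigma$-field of everything seen, and let $\tau=\sup_i\mathbb P\{W_i\text{ is seen}\}$. Norms in this section are $L^2$ norms unless marked otherwise.

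LEMMA 6.1. *If $\phi$ belongs to the sum of the Wiener chaoses of $W$ of orders $1,\dots,r$, then*

$$\|\mathbb E\{\phi\mid\mathcal F\}\|^2\le r^2\big(\tau+3^r\sqrt{p_0}\big)\|\phi\|^2.$$

PROOF. Put $\alpha=3^r\sqrt{p_0}$. We may assume that $\alpha<1$, and that $\phi$ depends on finitely many $W_i$. Given $\mathcal F$, the unseen $W_i$ are independent, each conditioned to be tame. Write $\mathbb E_i'$ for integration over $W_i$ with this conditioned law.

Let $\mathcal P_i$ be the sum of the chaoses of $W_i$ of orders $1,\dots,r$. For $h\in\mathcal P_i$ and any constant $\lambda$, hypercontractivity [9] gives $\|h-\lambda\|_4^2\le3^r\|h-\lambda\|^2$. By the Cauchy–Schwarz inequality,

$$\mathbb E\{(h-\lambda)^2;\ W_i\text{ tame}\}\ge(1-\alpha)\|h-\lambda\|^2\ge(1-\alpha)\|h\|^2.$$

Hence

$$\mathbb E_i'(h-\mathbb E'_ih)^2\ge(1-\alpha)\|h\|^2.\tag{6.1}$$

Decompose $\phi$ orthogonally as $\sum_{m=1}^r\phi^{(m)}$, where $\phi^{(m)}=\sum_{|S|=m}\phi_S$ and $\phi_S\in\bigotimes_{i\in S}\mathcal P_i$. Condition on $\mathcal F$, and let $S$ be a set of $m$ unseen indices. The $S$-component in the conditional Hoeffding decomposition of $\phi^{(m)}$ is $\prod_{i\in S}(1-\mathbb E_i')\phi_S$, since no other term depends on all the variables in $S$. Tensorizing (6.1) gives

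$$\operatorname{Var}(\phi^{(m)}\mid\mathcal F)\ge(1-\alpha)^m\sum_{|S|=m,\ S\text{ unseen}}\|\phi_S\|^2.$$

Each $S$ is unseen with probability at least $1-m\tau$. Taking expectations, we find that $\|\mathbb E\{\phi^{(m)}\mid\mathcal F\}\|^2\le m(\tau+\alpha)\|\phi^{(m)}\|^2$. Now sum over $m$ and use the Cauchy–Schwarz inequality. $\square$

The second inequality is a form of the rotation argument of Maurey and Pisier [13].

LEMMA 6.2. *Let $T$ be a bounded measurable function of two independent Gaussian families $W'$ and $W''$, which is $L_1$-Lipschitz and $L_2$-Lipschitz along their respective Cameron–Martin spaces. Let $\tilde T$ be obtained on replacing them by*
$$W'\cos\vartheta_1+\hat W'\sin\vartheta_1\quad\text{and}\quad W''\cos\vartheta_2+\hat W''\sin\vartheta_2,$$
*where hats denote independent copies and $\vartheta_1,\vartheta_2\ge0$. Then, for almost every $t$,*

$$\mathbb P\{\mathbf 1_{T\le t}\ne\mathbf 1_{\tilde T\le t}\}\le(\vartheta_1L_1+\vartheta_2L_2)\frac d{dt}\mathbb P\{T\le t\}.$$

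PROOF. Perform the two rotations together, at constant speeds. At each time, the velocity is Gaussian and independent of the position. For smooth cylindrical $U$, it follows that

$$\mathbb E|U-\tilde U|\le\vartheta_1\mathbb E|\nabla'U|+\vartheta_2\mathbb E|\nabla''U|.$$

By density, this holds on the Gaussian Sobolev space $\mathbb D^{1,2}$. That space contains $T$, with $|\nabla'T|\le L_1$ and $|\nabla''T|\le L_2$ [3, Section 5.11]. Take $U=\Psi(T)$, where $\Psi'=\psi\ge0$ is continuous with compact support. We obtain

$$\int\psi(t)\,\mathbb P\{\mathbf 1_{T\le t}\ne\mathbf 1_{\tilde T\le t}\}\,dt\le(\vartheta_1L_1+\vartheta_2L_2)\,\mathbb E\psi(T).$$

This is an inequality between measures, and the lemma follows on differentiating. $\square$

**7. Back to the main proof.** Put $\gamma=a/8$. The next proposition says that once connections are unlikely at one scale, their probability at a larger scale is very sensitive to $t$.

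PROPOSITION 7.1. *Let $r$ be a sufficiently large integer, and put $s=r^{18}$. Suppose that $m\ge s$, $t_*\in(0,\eta]$ and $\theta_m(t_*)\le s^{-N}$. Then, for $n=sm$,*

$$\theta_n'(t)\ge C^{-1}r^\gamma\,\theta_n(t)$$

*for all $t\in(0,t_*)$ outside a set of measure at most $1/s$. The constant does not depend on $r$, $m$ or $t_*$.*

The proof takes up Sections 7.1–7.3.

7.1. *Splitting the field.* Write frequencies as $(p,\pm\zeta)$, with $p\in\mathbb R^{N-1}$ and $\zeta\ge0$. Let $\lambda=(|p|^2+\zeta^2)^{1/2}$, and let $\nu$ be the law of $\lambda$ under $\mu$. By isotropy, the conditional density of $p$ given $\lambda$ is $2/(|S^{N-1}|\lambda^{N-2}\zeta)$ on $\{|p|<\lambda\}$.

Fix a smooth $\chi_0:[0,\infty)\to[0,1]$ which vanishes on $[0,1]$ and equals one on $[2,\infty)$. Put $\chi=\chi_0(r\zeta)\mathbf 1_{\lambda\le r}$. We realize $y$ as an independent sum $y^{(1)}+y^{(2)}$, whose components have spectral measures $\chi^2\mu$ and $(1-\chi^2)\mu$.

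The second field is small. Separating the cases $\lambda\le r^{-1/2}$, $r^{-1/2}<\lambda\le r$ and $\lambda>r$, and using (3.2), we see that $\mu\{\chi\ne1\}\le Cr^{-a/2}$. By the Cauchy–Schwarz inequality,

$$\int(1+\lambda)^4(1-\chi^2)\,d\mu\le Cr^{-2\gamma}.\tag{7.1}$$

The first field can be generated by noise on the floor. For $x=(x',z)$, define the real kernel

$$\psi_1(x',z,\lambda)=(2\pi)^{-(N-1)/2}\int_{|p|<\lambda}e^{\sqrt{-1}\,p\cdot x'}\,\chi\,\Big(\frac2{|S^{N-1}|\lambda^{N-2}\zeta}\Big)^{1/2}\cos(\zeta z)\,dp,$$

and define $\psi_2$ in the same way with $\sin(\zeta z)$. By Plancherel's theorem, each component of $y^{(1)}$ can be realized as

$$\sum_{l=1,2}\int\psi_l(x'-v,z,\lambda)\,W^l(dv,d\lambda),$$

where the $W^l$ are independent white noises with intensity $dv\,\nu(d\lambda)$. For $i\in\mathbb Z^{N-1}$, let $W_i$ be all the noise, for all $k$ components, with $v\in i+[0,1)^{N-1}$. Let $f_i$ be its contribution, so that $y^{(1)}=\sum_if_i$.

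The integrand defining $\psi_l$ is supported where $1/r\le\zeta\le\lambda\le r$. There we have $|\partial_p^\alpha\zeta|\le C_\alpha r^{3|\alpha|-1}$ for $|\alpha|\geq1$. Each integration by parts in $p$ therefore gains a factor $Cr^3(1+|z|)/|x'|$. In the region

$$|x'|\ge s/2,\qquad|z|\le2|x'|^{2/3},$$

this factor is at most $C|x'|^{-1/6}$. So in this region every derivative of $\psi_l$ decays faster than any power of $|x'|$, uniformly in $r$ and $\lambda$.

Put $R_b=\lceil\max(s,|b_N|^{3/2})\rceil$. We call $W_i$ *tame* if

$$\|f_i\|_{Q_b^+}\le|i-b'|^{-4N}\qquad\text{for every block }b\text{ with }|i-b'|>R_b.$$

By the tail bound, summed over $b$, this fails with probability at most $p_0=e^{-s}$ when $r$ is large. For $R\ge R_b$, the tame sites with $|i-b'|>R$ together contribute at most $R^{-3N}$ to $\|y\|_{Q_b^+}$.

7.2. *An exploration.* Let $\omega_t(R)$ be the probability that some score of a given block lies within $2R^{-3N}$ of $t$. It is the same for all blocks, and $\int\omega_t(R)\,dt\le CR^{-3N}$. By Markov's inequality,

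$$\sum_{R\ge s}R^{N-1}\omega_t(R)\le1/s\tag{7.2}$$

for all $t$ outside a set of measure at most $1/s$. Fix $t\in(0,t_*)$ satisfying (7.2).

The extra randomness of our exploration consists of $y^{(2)}$ and a uniform $J\in\{1,\dots,n\}$. It uses three operations.

- To *test* a block $b$, look at all $W_i$ with $|i-b'|\le R$, for $R=R_b,R_b+1,\dots$. At each step, the scores of $b$ are known up to an error of $R^{-3N}$. Stop as soon as all their estimates are more than $R^{-3N}$ from $t$.
- To *trace* $b$, test it, and if it is defective, go on to test its whole defective cluster and the neighbours of that cluster.
- To *inspect* $b$, trace it and its neighbours.

A test has stopped by radius $R$ if all the true scores are more than $2R^{-3N}$ from $t$. By (7.2), it stops almost surely. An inspection tells us whether $b$ is accessible, and which of its cells are open.

The exploration has two stages. In the first, trace all floor blocks in the band $||b'|-J|\le\sqrt n+1$. Then inspect those blocks of the shell $\{|b'|=J\}$ which lie within distance one of the floor or of a cluster just found. In the second, follow all paths of open, accessible cells in $\{|b'|\le n\}$ that start in these blocks, inspecting each block that contains or touches a cell reached. Both stages end almost surely. We declare that $E_n(t)$ occurs if the cells reached contain a path from the column $b'=0$ to $\{|b'|=n\}$.

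Any such path crosses the shell. So the declaration is correct unless the first stage misses an accessible block of the shell. In that case, some floor block $b$ has a defective cluster of diameter at least $\max(\sqrt n,|b'|-n-1)$. By Lemma 4.1,

$$\mathbb P\{\text{the declaration is wrong}\}\le n^{-40N}.\tag{7.3}$$

LEMMA 7.2. *For this exploration, $\tau\le C/s$.*

PROOF. Fix $i$. Let $|b-i|$ be the distance from $b$ to $(i,0)$, and put $d_b=\max(s,|b-i|)$. By Lemma 4.1 and (7.2), the following hold outside an event of probability $C/s$:

(a) $W_i$ is tame;

(b) the cluster of every defective block $b$ has diameter at most $d_b^{1/2}$;

(c) if $|b-i|>s$, no score of $b$ lies within $2(|b-i|-1)^{-3N}$ of $t$.

Call a block a *source* if it is a floor block of the band, or if it contains a cell reached in the second stage. Every tested block $b$ is linked to a source by at most two defective clusters and a bounded number of further steps. It is linked to the floor in the same way. By (b), it follows that $|b_N|\le Cd_b^{1/2}$, and that there is a source within $Cd_b^{1/2}$ of $b$.

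Suppose that a tested block has $|b-i|>s$. Its height is then so small that $|b-i|=|b'-i|$ and $R_b\le|b'-i|-1$. By (c), its test stops before reaching $i$. Thus $W_i$ can be seen only if there is a source within distance $2s$ of $(i,0)$.

Since $s\le m$ and $\sqrt n\le m$, such a source leaves two possibilities. The first is that $||i|-J|\le6m$, which has probability at most $Cm/n=C/s$. The second is that a translate of $E_m(t)$ starts from one of the $Cs^{N-1}$ columns near $i$. This has probability at most $Cs^{N-1}\theta_m(t_*)\le C/s$. $\square$

7.3. *The differential inequality.* Write $\theta=\theta_n(t)$ and $g=\mathbf 1_{E_n(t)}-\theta$. Since $\theta\le1/2$, Proposition 5.1 gives

$$\|g\|^2=\theta(1-\theta)\ge\theta/2\ge n^{-5N}/2.$$

By (7.3), there is thus an $\mathcal F$-measurable $\hat g$ with $\|g-\hat g\|\le\|g\|/10$.

Let $\phi$ be the projection of $g$ on the chaoses of $W$ of orders $1,\dots,r$. By Lemmas 6.1 and 7.2,

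$$\|\phi\|^2=\mathbb E\{g\phi\}\le\|g-\hat g\|\,\|\phi\|+\|\hat g\|\,\|\mathbb E\{\phi\mid\mathcal F\}\|\le\Big(\frac1{10}+\frac{Cr}{\sqrt s}\Big)\|g\|\,\|\phi\|.$$

So $\|\phi\|\le\|g\|/2$ for large $r$.

Now perturb the field. Rotate $W$ towards an independent copy by the angle $\vartheta_1\in(0,\pi/2)$ with $\cos^r\vartheta_1=e^{-2}$, so that $\vartheta_1\le2/\sqrt r$. Replace $y^{(2)}$ by an independent copy, which corresponds to $\vartheta_2=\pi/2$. Let $\tilde g$ and $\tilde E_n(t)$ refer to the perturbed field. The rotation multiplies the $l$th chaos of $\mathbb E\{g\mid W\}$ by $\cos^l\vartheta_1$, and so

$$\mathbb E\{g\tilde g\}\le\|\phi\|^2+e^{-2}\|g\|^2\le\|g\|^2/2.$$

Consequently,

$$\mathbb P\{E_n(t)\,\triangle\,\tilde E_n(t)\}=2\big(\|g\|^2-\mathbb E\{g\tilde g\}\big)\ge\theta/2.\tag{7.4}$$

Let $T$ be the infimum of the $t\in[0,\eta]$ for which $E_n(t)$ occurs, with $T=\eta$ if there are none. For all but countably many $t\in(0,\eta)$, the events $E_n(t)$ and $\{T\le t\}$ agree almost surely.

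Since all scores are $1$-Lipschitz, adding $h$ to the field changes $T$ by at most $\|h\|_{\mathbb R^N}$. A Cameron–Martin shift of unit norm changes each derivative of a Gaussian field by at most its standard deviation. Lemma 6.2 therefore applies with $L_1=C$ and, by (7.1), $L_2=Cr^{-\gamma}$. Together with (7.4), it gives

$$\theta_n(t)/2\le C(r^{-1/2}+r^{-\gamma})\,\theta_n'(t)$$

for almost every $t\in(0,t_*)$ satisfying (7.2). This proves Proposition 7.1. $\square$

7.4. *Completing the proof of Theorem 3.1.* Suppose that (4.2) fails, so that $\theta_n(\eta)\to0$. Take $r_0$ large, and put

$$r_{j+1}=r_j^2,\qquad s_j=r_j^{18},\qquad t_0=\eta,\qquad t_{j+1}=t_j-r_j^{-\gamma/2}.$$

If $r_0$ is large enough, all the $t_j$ are positive. Choose $m_0\ge s_0$ with $\theta_{m_0}(\eta)\le s_0^{-6N}$, and let $m_{j+1}=s_jm_j$. Then $m_j=m_0s_j/s_0\ge s_j$.

We claim that

$$\theta_{m_j}(t_j)\le s_j^{-6N}\qquad\text{for all }j.$$

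Assume this for $j$. The function $\log\theta_{m_{j+1}}$ is nondecreasing and nonpositive, so integrating Proposition 7.1 over $(t_{j+1},t_j)$ gives

$$\theta_{m_{j+1}}(t_{j+1})\le\exp\{-C^{-1}r_j^\gamma(r_j^{-\gamma/2}-s_j^{-1})\}\le s_{j+1}^{-6N},$$

provided again that $r_0$ is large. This proves the claim.

It follows that $\theta_{m_j}(0)\le(m_0/s_0)^{6N}m_j^{-6N}$ for all $j$, which contradicts Proposition 5.1. Thus (4.2) holds, and the theorem is proved. $\square$

**8. Beyond the theorem.** The value of $\varepsilon$ that we obtain is very small, and depends on the covariance. In particular, for $k=1$ and $d=3$ we have established a sponge only at levels near zero, and not on the whole interval $|u|<1$ suggested by (1.1). We also say nothing about the number of unbounded components.

The main case left open is $d=c+1$ with $c\ge2$, in which the excursion set consists of curves. For $c=2$, simulations going back to Vachaspati and Vilenkin [21] indicate that infinite vortex lines exist. Our argument has no spare dimension there, and since the corresponding statement is false for $c=1$, a proof would need an ingredient that distinguishes the codimensions.

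## REFERENCES

[1] ADLER, R. J. and TAYLOR, J. E. (2007). *Random Fields and Geometry*. Springer, New York.

[2] ALEXANDER, K. S. (1996). Boundedness of level lines for two-dimensional random fields. *Ann. Probab.* **24** 1653–1674.

[3] BOGACHEV, V. I. (1998). *Gaussian Measures*. Amer. Math. Soc., Providence, RI.

[4] DEWAN, V. and MUIRHEAD, S. (2023). Upper bounds on the one-arm exponent for dependent percolation models. *Probab. Theory Related Fields* **185** 41–88.

[5] DREWITZ, A., PRÉVOST, A. and RODRIGUEZ, P.-F. (2018). The sign clusters of the massless Gaussian free field percolate on $\mathbb Z^d$, $d\ge3$ (and more). *Comm. Math. Phys.* **362** 513–546.

[6] DUMINIL-COPIN, H., RAOUFI, A. and TASSION, V. (2019). Sharp phase transition for the random-cluster and Potts models via decision trees. *Ann. of Math.* **189** 75–99.

[7] DUMINIL-COPIN, H., RIVERA, A., RODRIGUEZ, P.-F. and VANNEUVILLE, H. (2023). Existence of an unbounded nodal hypersurface for smooth Gaussian fields in dimension $d\ge3$. *Ann. Probab.* **51**. arXiv:2108.08008.

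[8] GOTT, J. R., MELOTT, A. L. and DICKINSON, M. (1986). The sponge-like topology of large-scale structure in the universe. *Astrophys. J.* **306** 341–357.

[9] JANSON, S. (1997). *Gaussian Hilbert Spaces*. Cambridge Univ. Press, Cambridge.

[10] MOLCHANOV, S. A. and STEPANOV, A. K. (1983). Percolation in random fields. I. *Theoret. and Math. Phys.* **55** 478–484.

[11] MUIRHEAD, S. (2022). Percolation of strongly correlated Gaussian fields II. Sharpness of the phase transition. arXiv:2206.10724.

[12] MUIRHEAD, S., RIVERA, A. and VANNEUVILLE, H. (2020). The phase transition for planar Gaussian percolation models without FKG. With an appendix by L. Köhler-Schindler. arXiv:2010.11770.

[13] PISIER, G. (1986). Probabilistic methods in the geometry of Banach spaces. In *Probability and Analysis. Lecture Notes in Math.* **1206** 167–241. Springer, Berlin.

[14] RIVERA, A. (2021). High-dimensional monochromatic random waves approximate the Bargmann–Fock field. Preprint.

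[15] RODRIGUEZ, P.-F. and SZNITMAN, A.-S. (2013). Phase transition and level-set percolation for the Gaussian free field. *Comm. Math. Phys.* **320** 571–601.

[16] SARNAK, P. (2017). Topologies of the zero sets of random real projective hypersurfaces and of monochromatic waves. Lecture.

[17] SCHRAMM, O. and STEIF, J. E. (2010). Quantitative noise sensitivity and exceptional times for percolation. *Ann. of Math.* **171** 619–672.

[18] SHEFFIELD, S. and YADIN, A. (2014). Tricolor percolation and random paths in 3D. *Electron. J. Probab.* **19**.

[19] TAYLOR, J. E. and ADLER, R. J. (2009). Gaussian processes, kinematic formulae and Poincaré's limit. *Ann. Probab.* **37** 1459–1482.

[20] THOM, R. (1954). Quelques propriétés globales des variétés différentiables. *Comment. Math. Helv.* **28** 17–86.

[21] VACHASPATI, T. and VILENKIN, A. (1984). Formation and evolution of cosmic strings. *Phys. Rev. D* **30** 2036–2045.

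[22] WONGKEW, R. (1993). Volumes of tubular neighbourhoods of real algebraic varieties. *Pacific J. Math.* **159** 177–184.
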